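\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist{noitemsep,topsep=3pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}[theorem]{Algorithm}

\newcommand{\val}{\operatorname{val}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\lmax}{\lambda_{\max}}

\title{Deterministic and Exact Fully-dynamic Minimum Cut\\
of Subpolynomial Size without Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of El-Hayek, Henzinger, and Li (SODA 2026)
that a minimum cut of size at most $2^{O(\log^{3/4-c}n)}$ can be maintained
exactly and deterministically in $n^{o(1)}$ amortized time per edge update. Our
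algorithm handles cuts of size up to $k$ in
$2^{O(\sqrt{\log n\log(k\log n)})}$ amortized time, which is subpolynomial for
every $k=n^{o(1)}$.

The proof needs neither expander decompositions nor local cut enumeration. It
imports only dynamic minimum spanning forests and top trees. Its main ingredient
is a data structure for the smallest prefix cut of a changing vertex order.
\end{abstract}

\section{Introduction}

A minimum cut of an undirected, unweighted graph is a smallest set of edges
separating its vertices into two parts. For a static graph it can be computed in
near-linear time, with randomization~\cite{Kar00} or without~\cite{HLRW24}.

When edges are inserted and deleted, the known bounds depend on the size $\lambda$
of the minimum cut. Thorup~\cite{Tho07} used tree packings to get
$\tilde O(\sqrt n)$ update time for polylogarithmic $\lambda$, and de Vos and
Christiansen~\cite{dVC25} improved the dependence on $\lambda$. For unrestricted
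$\lambda$, Kenneth-Mordoch and Krauthgamer~\cite{KK26} achieve
$\tilde O(n^{12/13})$. Jin, Sun, and Thorup~\cite{JST24} reached $n^{o(1)}$
worst-case time for $\lambda=(\log n)^{o(1)}$. Building on their approximation
algorithm~\cite{EHL25}, El-Hayek, Henzinger, and Li~\cite{EHL26} then obtained
$n^{o(1)}$ deterministic amortized time for $\lambda\le2^{O(\log^{3/4-c}n)}$ and
any $c>0$. Very recently, El-Hayek, Henzinger, Lolck, and Zheng~\cite{EHLZ26}
extended the same framework to all $\lambda=n^{o(1)}$, using randomization. All of
these subpolynomial algorithms refine a dynamic expander decomposition.

In this paper we return to tree packings and show that they are enough. The
resulting proof of the theorem of~\cite{EHL26} takes a few pages, and it covers
the range of~\cite{EHLZ26} deterministically.

\paragraph{Our main result and its applications.}
As in~\cite{EHL26}, the graph may be disconnected, and we look for a
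\emph{minimum proper cut}, that is, a smallest cut containing at least one edge.

\begin{theorem}[Dynamic Minimum Proper Cut]\label{thm:main}
Let $G$ be an unweighted graph on $n$ vertices under edge insertions and
deletions, and let $1\le k\le n$. There is a deterministic algorithm that, after
every update,
\begin{enumerate}
\item outputs the size and the edges of a minimum proper cut, and stores its two
sides implicitly, if $G$ has a proper cut of size at most $k$;
\item reports that there is no such cut otherwise.
\end{enumerate}
Preprocessing an initial graph with $m$ edges and handling $U$ updates takes total
time
\[
(n+m+U)\cdot 2^{O\left(\sqrt{\log n\,\log(k\log n)}\right)} .
\]
Either side of the cut can be listed in time linear in its number of vertices.
\end{theorem}

Taking $k=\lmax$ solves the Bounded Dynamic Minimum Proper Cut problem
of~\cite{EHL26} in $n^{o(1)}$ amortized time, which is the main theorem of that
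paper. We do not need its promise that the minimum proper cut stays above
$\lmin\ge\lmax/1.2$. The algorithm also keeps a spanning forest of $G$. If $G$ is
disconnected, a tree of this forest is one side of a minimum cut, and otherwise
every cut is proper. This gives the second form of their result, in a wider range.

\begin{corollary}[Exact Minimum Cut]
For every $k=n^{o(1)}$, in particular for $k=2^{O(\log^{3/4-c}n)}$, a
deterministic algorithm with $n^{o(1)}$ amortized update time maintains a minimum
cut and its exact size whenever that size is at most $k$.
\end{corollary}

For $k=n^{\varepsilon}$ with fixed $\varepsilon>0$, the update time is
$n^{O(\sqrt\varepsilon)}$, the bound that~\cite{EHLZ26} obtains with
randomization.

\paragraph{Organization.}
Section~\ref{sec:prelims} fixes notation and states the two results that we
import. Section~\ref{sec:overview} outlines the proof and says where its ideas
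come from. Section~\ref{sec:prefix} builds the PrefixCut data structure, and
Section~\ref{sec:layout} applies it to the cuts of a dynamic tree.
Section~\ref{sec:packing} supplies the trees. Section~\ref{sec:dynamic} proves
Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Problem Definition.}
Graphs are undirected and may have parallel edges, but no loops. A \emph{cut} is a
set $\emptyset\ne S\subsetneq V$. Its edges are those with exactly one end in $S$,
and its \emph{size} is their number. A graph is \emph{$j$-edge-connected} if every
cut has size at least $j$. Keeping only $k+1$ copies of any edge of larger
multiplicity neither changes nor creates a cut of size at most $k$. We may
therefore assume that $G$ always has $n^{O(1)}$ edges.

\paragraph{Definitions and Notations.}
An edge $g$ of a tree $T$ on $V$ \emph{induces} the cut formed by a component of
$T-g$. A \emph{swap} replaces one edge of $T$ by another so that $T$ remains a
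tree.

\begin{theorem}[Holm, de Lichtenberg, and Thorup~\cite{HLT01}]\label{thm:msf}
The minimum spanning forest of a graph with at most $N$ vertices and edges,
initially without edges, can be maintained deterministically in $O(\log^4N)$
amortized time per edge insertion or deletion.
\end{theorem}

We always use totally ordered weights, so the forest is unique. An update adds at
most one edge to it and removes at most one. Parallel edges are accommodated by
subdividing them.

Let $T$ be a tree in which at most two vertices are \emph{exposed}. A
\emph{boundary vertex} of a subtree is a vertex of it that is exposed or is
incident to an edge outside the subtree. A \emph{cluster} is a subtree with at
least one edge and at most two boundary vertices. A \emph{top tree} is a binary
tree of clusters whose leaves are the edges of $T$ and whose root is $T$. Each of
its other clusters is the union of its two children, which share exactly one
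vertex.

\begin{theorem}[Alstrup, Holm, de Lichtenberg, and Thorup~\cite{AHLT05}]
\label{thm:top}
Top trees for a forest on $n$ vertices can be maintained deterministically in
$O(\log n)$ time per operation, where an operation links two trees, cuts an edge,
or makes two given vertices of a tree its exposed vertices. An operation removes
$O(\log n)$ clusters top-down and then creates $O(\log n)$ clusters bottom-up. All
other clusters keep their children and their boundary vertices.
\end{theorem}

\paragraph{Choice of parameter values.}
We assume $n\ge4$, write $\log$ for the binary logarithm, and set
$\Lambda=2^{\sqrt{\log n\log(k\log n)}}$. Since $k\le n$, both $k$ and $\log n$
are at most $\Lambda^{O(1)}$. Our goal is amortized update time $\Lambda^{O(1)}$.

\section{Technical Overview}\label{sec:overview}

\subsection{Overview of~\cite{EHL26}}

That algorithm starts from the dynamic expander decomposition of~\cite{GRST21}. It
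enumerates cuts of small volume by tree packing and color coding, and splits
expanders along those that are boundary-sparse. Pieces with small boundary go
through a separate fragmenting procedure taken from~\cite{HLRW24}. The pieces are
then contracted and the algorithm recurses, while cuts lost in the contraction are
tracked in mirror clusters. The algorithm of~\cite{EHLZ26} has the same parts,
with a randomized enumeration.

\subsection{Our techniques}

We replace this construction by three steps.

\paragraph{Postponing deletions.}
To test whether the graph is $j$-edge-connected, we carry out a deletion only when
the stored graph $H$ is $j$-edge-connected. Then $H$ is never more than one edge
$uv$ short of being $j$-edge-connected. A cut of size less than $j$ separates $u$
from $v$, and a short calculation shows that some tree of a greedy packing crosses
it only once.

\paragraph{From trees to orders.}
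A top tree lists the vertices so that every cut induced by an edge of the
$u$--$v$ path is a prefix of the list. A change of the tree alters $O(\log n)$
adjacencies of the list. It remains to maintain the smallest prefix cut.

\paragraph{Prefix cuts.}
After a few changes, the list consists of a few intact intervals of the old list,
permuted and possibly reversed. A prefix cut splits at most one of them. Had it
split none, $k+1$ successive spanning forests on the contracted intervals would
preserve all cuts of size at most $k$. Our key observation,
Lemma~\ref{lem:key}, is that one split interval does no harm if the edges are
grouped by dyadic scale and the forests are built in four sorted orders. This
compresses the instance to a size roughly proportional to the number of changes,
and we recurse.

\paragraph{Sources of the ideas.}
The closest earlier work in method is Thorup's~\cite{Tho07}, which maintains the
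smallest cut that crosses a packed tree once, in $\tilde O(\sqrt n)$ time. His
theorem that some packed tree crosses a minimum cut only once is harder than the
special case that we need and prove. Dynamic greedy packings, and the argument of
Lemma~\ref{lem:packupdate}, are due to Thorup and Karger~\cite{TK00}. Their
analysis is the multiplicative weights method~\cite{PST95}. Successive spanning
forests are the certificates of Nagamochi and Ibaraki~\cite{NI92}, and keeping
extreme edges between pieces of a tree goes back to Frederickson~\cite{Fre97}.
Recursing on a periodically rebuilt, compressed instance is a standard scheme;
see~\cite{HK97,JS21,MPY26}. Postponing updates that would break an invariant
appears in~\cite{EGIS96}, and~\cite{EHL26} also delays updates to keep the minimum
cut from becoming too small.

\section{A deterministic PrefixCut data structure}\label{sec:prefix}

This section contains the core of the proof. We state the problem in a form that
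is preserved by compression.

\begin{definition}[Chorded Path]
A \emph{chorded path} $P$ is a path on at least two nodes together with a matching
on these nodes. The edges of the path are \emph{links} and have nonnegative
integer weights $w$. The edges of the matching are \emph{chords}. A chord
\emph{crosses} a link $\ell$ if its ends lie on different sides of $\ell$ along
the path. The \emph{value} $\val(\ell)$ is $w(\ell)$ plus the number of chords
crossing $\ell$.

An \emph{edit} names a nonempty set of \emph{touched} nodes, whose number is its
\emph{size}. It may create and delete touched nodes, and it may add, remove or
reweight links, and add or remove chords, whose ends are both touched. The result
must again be a chorded path.
\end{definition}

For example, moving or reversing a subpath is an edit of size at most six.

\begin{theorem}[PrefixCut]\label{thm:prefix}
Let $N\ge\max\{k,4\}$ be given. Suppose that a chorded path undergoes edits, and
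that its initial number of nodes plus the total size of the edits is at most $N$.
A deterministic data structure reports, after each edit, a link of minimum value,
this value, and the chords crossing the link, or else that all values exceed $k$.
Its total time is $N\cdot2^{O(\sqrt{\log N\log(k\log N)})}$.
\end{theorem}

\subsection{Description of the algorithm}

For a large enough constant $C$, put
\[
h=\lceil\log N\rceil+1,\qquad \rho=Ckh^3,\qquad
\beta=2^{\sqrt{\log N\log\rho}},\qquad B=\rho\beta .
\]
The algorithm works in phases. At the start of a phase we number the nodes
$1,\dots,s$ along the path. The nodes, links and chords present at that time are
\emph{old}, and those added later in the phase are \emph{new}.

\paragraph{Blocks.}
The interval $[1,s]$ is \emph{canonical}, and so are the left and right halves of
every canonical interval with at least two nodes. Each node lies in at most $h$
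canonical intervals. We maintain a partition of $[1,s]$ into canonical intervals,
called \emph{blocks}, starting with the single block $[1,s]$. Before each edit, we
halve blocks until every touched old node is a singleton block.

An old link or chord is \emph{inner} if both its ends lie in one block. No edit
has affected a link or chord with an end in a non-singleton block. In particular,
such a block is still a subpath of the current path, in one of its two directions.

\paragraph{Selected chords.}
For a canonical interval $D$, let $E_D$ be the set of old chords with one end in
each half of $D$. These sets partition the old chords. We sort $E_D$ in four ways:
by the end in the left half or by the end in the right half, and increasingly or
decreasingly.

For each $D$, each of the four orders, and $i=1,\dots,k+1$, define a graph
$\Gamma_i$ on $D$ and a set $F_i$ of chords as follows. The edges of $\Gamma_i$
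are the inner links within $D$ and the chords of
$E_D\setminus(F_1\cup\dots\cup F_{i-1})$. Links are lighter than chords, and a
chord is lighter than those after it in the order. The set $F_i$ consists of the
chords in the minimum spanning forest of $\Gamma_i$. These graphs depend on the
edits only through the blocks.

A chord is \emph{selected} if it is new or lies in some $F_i$, for some $D$ and
some order. A chord that is neither inner nor selected is \emph{dropped}.

\begin{lemma}\label{lem:facts}
The following hold throughout a phase.
\begin{enumerate}[label=(\alph*)]
\item Every $\Gamma_i$ only loses edges, and a selected chord stays selected.
\item No inner chord is selected. An old chord with an end that is a singleton
block is selected.
\item If there are $p$ blocks, then at most $4(k+1)hp$ old chords are selected.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We show by induction on $i$ that $F_1\cup\dots\cup F_i$ only grows. Halving a
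block creates no inner link, so by the induction hypothesis $\Gamma_i$ only loses
edges. An edge of a minimum spanning forest remains in it when other edges are
deleted. Hence a chord can leave $F_i$ only by joining an earlier set.

(b) The links of $\Gamma_i$ are acyclic and lightest, so all of them are in its
minimum spanning forest, and an inner chord would close a cycle. A singleton block
has no inner link, so its old chord is the only edge at that node in the
corresponding graphs $\Gamma_1$, and lies in $F_1$.

(c) If $D$ lies inside a block, then $F_i$ is empty. Otherwise $D$ is a union of
blocks, and $F_i$ is a forest on these blocks. Each block is contained in at most
$h$ canonical intervals.
\end{proof}

\paragraph{The compressed path.}
For a link $\ell$ of the current path $P$, let $w'(\ell)$ be $w(\ell)$ plus the
number of inner chords crossing $\ell$. An inner chord crosses only links of its
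own block. Thus $w'(\ell)=w(\ell)$ unless $\ell$ is inner, and for an inner link
$w'(\ell)$ changes only when its block is halved.

A node of $P$ is \emph{kept} if it is new, is the first or last node of a block,
or is an end of a selected chord. Both ends of $P$ are kept. The \emph{compressed
path} $P'$ consists of the kept nodes, in the order of $P$, and the selected
chords of $P$. Each link of $P'$ stands for the subpath of $P$ between two
consecutive kept nodes. This subpath is a single non-inner link or an interval of
a block. The weight of the link in $P'$ is the minimum of $w'$ over the subpath,
and a link attaining the minimum is stored as its \emph{witness}.

\begin{algo}[PrefixCut]\label{alg:prefix}
An instance has a \emph{budget} $t$, which bounds its initial number of nodes plus
the total size of its edits. The top instance has budget $N$. If $t\le B$, scan
$P$ after each edit to find the answer. Otherwise proceed as follows.

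\smallskip\noindent Starting a phase:
\begin{enumerate}
\item Number the nodes, create the block $[1,s]$, and build all $\Gamma_i$ with
Theorem~\ref{thm:msf}. Store the kept old nodes in a search tree.
\item Start a fresh recursive instance with budget $t/\beta$ on $P'$, which has
two nodes.
\end{enumerate}
Creating a block:
\begin{enumerate}
\item Scan it to compute $w'$ on its links. For each link with $w'\le k$, store
the inner chords crossing it. Build a range-minimum tree for $w'$.
\end{enumerate}
Halving a block $X$:
\begin{enumerate}
\item Create its two halves. For each canonical $D\supseteq X$, each order, and
$i=1,\dots,k+1$ in turn, delete from $\Gamma_i$ the link between the halves and
the chords that have entered $F_1\cup\dots\cup F_{i-1}$.
\item Bring $P'$ up to date with one edit, sent to the recursive instance. It
touches the kept nodes of $X$, the ends of the newly selected chords, and the
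neighbors of these ends in $P'$.
\end{enumerate}
Handling an edit:
\begin{enumerate}
\item If this edit would raise the total size of the edits of the phase above
$t/B$, apply it to $P$ and start a new phase.
\item Otherwise, halve blocks until all touched old nodes are singletons. Apply
the edit to $P$, and send the same edit to the recursive instance.
\end{enumerate}
Reporting:
\begin{enumerate}
\item If the recursive instance reports a link, report its witness with the same
value. The crossing chords are those reported recursively and the inner chords
crossing the witness. Otherwise report that all values exceed $k$.
\end{enumerate}
\end{algo}

\subsection{Correctness}

\begin{lemma}\label{lem:key}
If a dropped chord crosses a link $\ell$ of $P$, then at least $k+1$ selected
chords of $P$ cross $\ell$.
\end{lemma}

\begin{proof}
Let $e\in E_D$ be the dropped chord. Since $e$ is not inner, each half of $D$ is a
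union of blocks. Color the nodes of $P$ by their side of $\ell$. We first choose
one of the four orders so that
\begin{quote}
$(\ast)$\quad among the ends of $e$ and of the chords preceding $e$, any two that
lie in the same block have the same color.
\end{quote}
A block that does not contain $\ell$ has only one color. So any order will do
unless $\ell=\{q,q+1\}$ is an inner link of a block $Z\subseteq D$. In that case,
assume by symmetry that $Z$ is in the left half of $D$, and let $a$ be the end of
$e$ in that half. Sort by left ends, increasingly if $a\le q$ and decreasingly if
$a>q$. Then the left ends of $e$ and of its predecessors are all at most $q$ or
all greater than $q$, and their right ends are not in $Z$. This gives $(\ast)$.

Fix this order and any $i\le k+1$. As $e$ is not selected, it is an edge of
$\Gamma_i$ outside the minimum spanning forest. Its ends are therefore joined in
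that forest by a path $R$ made of inner links and of chords of $F_i$ that precede
$e$. The ends of $e$ are not singleton blocks, by Lemma~\ref{lem:facts}(b). No
other node of $R$ is one either, because a singleton block has degree at most one
in $\Gamma_i$. So all of $R$ is still present in $P$.

A maximal run of links in $R$ stays within one block, and by $(\ast)$ its two ends
have the same color. The ends of $e$ have different colors, so some chord of $F_i$
on $R$ crosses $\ell$. The sets $F_1,\dots,F_{k+1}$ are disjoint, which gives
$k+1$ different chords.
\end{proof}

\begin{lemma}
Algorithm~\ref{alg:prefix} reports correctly, provided that the recursive instance
does.
\end{lemma}

\begin{proof}
We first check that the recursive instance holds $P'$. Halving $X$ changes $w'$
only inside $X$. By Lemma~\ref{lem:facts}(a), its only other effects on $P'$ are
to add selected chords and kept nodes, where each added node subdivides a link
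within a block. The edit that we send covers all these changes. When an edit of
$P$ is applied, its touched nodes are kept. The links between them are not inner,
so they appear in $P'$ with the same weights. The chords between them are
selected, by Lemma~\ref{lem:facts}(b). Hence the same edit updates $P'$.

Let $\val'(\ell)$ be $w'(\ell)$ plus the number of selected chords crossing
$\ell$. Then $\val(\ell)-\val'(\ell)$ is the number of dropped chords crossing
$\ell$. So $\val'(\ell)\le\val(\ell)$, and by Lemma~\ref{lem:key} equality holds
whenever $\val'(\ell)\le k$. All links between two consecutive kept nodes are
crossed by the same selected chords. The minimum value in $P'$ is therefore
$\min_\ell\val'(\ell)$, and it is attained by the witness of any minimizing link
of $P'$. If this minimum exceeds $k$, so does every value in $P$. Otherwise the
witness has minimum value in $P$, and no dropped chord crosses it.
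\end{proof}

\subsection{Running time analysis}

\begin{lemma}\label{lem:phase}
In each phase of an instance with budget $t>B$, the recursive instance stays
within its budget, and the time spent outside it is $O(\rho^2t)$.
\end{lemma}

\begin{proof}
Let $\tau=t/B>1$. At most $\tau$ nodes are touched in the phase, so there are at
most $1+\tau h$ blocks. By Lemma~\ref{lem:facts}, only $O(kh^2\tau)$ old chords
are ever selected and only $O(kh^2\tau)$ old nodes are ever kept. Each old node
lies in at most $h$ blocks that get halved, and each newly selected chord accounts
for $O(1)$ further touched nodes. The edits caused by halving thus have total size
$O(kh^3\tau)$. Adding the forwarded edits and the two initial nodes gives at most
$\rho\tau=t/\beta$ when $C$ is large enough.

The canonical intervals have total length at most $sh\le th$. So the graphs
$\Gamma_i$ have $O(kth)$ nodes and edges in total. Each of their edges is inserted
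once and deleted at most once, which costs $O(kth^5)$ by Theorem~\ref{thm:msf}.
Creating blocks costs $O(kth)$. Finding neighbors and weights for the edits of
$P'$ costs $O(h)$ per touched node, and each report costs $O(k)$. All these terms
sum to $O(\rho^2t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prefix}]
Let $t\cdot f(t)$ be the maximum total time of an instance with budget $t$. For
$t\le B$ we have $f(t)=O(B)$. For $t>B$, a finished phase and the edit that ends
it use more than $t/B$ of the budget, so there are at most $B+1\le2B$ phases.
Lemma~\ref{lem:phase} gives
\[
f(t)\le\frac{2B}{t}\Bigl(O(\rho^2t)+\frac t\beta\,f(t/\beta)\Bigr)
=O(\beta\rho^3)+2\rho\,f(t/\beta).
\]
The recursion has depth $d\le\lceil\log N/\log\beta\rceil\le
\sqrt{\log N/\log\rho}+1$. Therefore
\[
f(N)=O\bigl(\beta\rho^3(2\rho)^d\bigr)=\rho^{O(1)}\,2^{O(\sqrt{\log N\log\rho})}.
\]
Finally, $\log\rho=O(\log(k\log N))=O(\log N)$, so the factor $\rho^{O(1)}$ is
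absorbed.
\end{proof}

\section{Laying out a Tree}\label{sec:layout}

We now use PrefixCut to search the cuts induced along a path of a dynamic tree.

\begin{theorem}[TreeCut]\label{thm:treecut}
Let $H$ be a graph on $V$, let $T$ be a tree on $V$, and let $u\ne v$ be vertices.
An operation inserts or deletes an edge of $H$, performs a swap in $T$, or
replaces the pair $(u,v)$. Let a bound $Q=n^{O(1)}$ on the sum of $n$, the initial
number of edges and the number of operations be given.

In total time $Q\Lambda^{O(1)}$, a deterministic data structure reports after each
operation either nothing or a cut of $H$, with its edges and implicit sides. If an
edge of the $u$--$v$ path in $T$ induces a cut of size $c\le k$ in $H$, then a cut
of size at most $c$ is reported.
\end{theorem}

\begin{lemma}\label{lem:layout}
We can maintain a linked list of $V$ in which, for every edge $g$ of the $u$--$v$
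path in $T$, the component of $T-g$ containing $u$ is a prefix. Each operation
takes $O(\log n)$ time and changes $O(\log n)$ adjacencies of the list.
\end{lemma}

\begin{proof}
Maintain a top tree of $T$ with $u$ and $v$ exposed. Each cluster $K$ has a list
$\pi(K)$ of its non-boundary vertices. The list is stored as an undirected path
with pointers to its two ends. If $K$ has two boundary vertices $a$ and $b$, the
ends are labeled $a$ and $b$, and we require the following.
\begin{quote}
For every edge $g$ of the $a$--$b$ path, the listed vertices on $a$'s side of $g$
come first when $\pi(K)$ is read from the end labeled $a$.
\end{quote}
For a single edge this is trivial. Now let $K$ have children $K_1$ and $K_2$ that
share the vertex $x$. This is a boundary vertex of both children. Any other vertex
is a boundary vertex of $K$ exactly when it is one of its own child. Form $\pi(K)$
by concatenating $\pi(K_1)$, then $x$ unless it is a boundary vertex of $K$, then
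$\pi(K_2)$. If a child's list has an end labeled $x$, turn that end toward the
middle.

Suppose that $K$ has two boundary vertices. We can name them so that $K_1$ has
boundary $\{a,x\}$ and $K_2$ has boundary $\{x,b\}$, where possibly $a=x$ or
$b=x$. Label the start of $\pi(K)$ with $a$ and its other end with $b$. An edge of
the $a$--$b$ path that belongs to $K_1$ lies on the $a$--$x$ path and has all of
$K_2$ on $b$'s side. The requirement for this edge thus follows from the one for
$K_1$. The case of $K_2$ is symmetric.

Creating a cluster adds at most two adjacencies, and removing the cluster deletes
them again. The desired list is $u,\pi(T),v$. An operation needs at most one cut,
one link and one exposure, so Theorem~\ref{thm:top} gives the bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:treecut}]
We encode $H$ and the list as a chorded path. Each vertex becomes a subpath with
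links of weight $k+1$. It consists of two end nodes and, between them, one node
for each incident edge. Each edge of $H$ becomes a chord between its two nodes.
Vertices that are adjacent in the list are joined by a link of weight $0$ between
end nodes, with each end node used at most once.

An update of $H$ is an edit of constant size. A change of the list is an edit of
size $O(\log n)$: remove the obsolete links of weight $0$, then attach the new
ones to free end nodes. Apply Theorem~\ref{thm:prefix} with $N=\Theta(Q\log n)$.

Only links of weight $0$ can have value at most $k$. The chords crossing such a
link are exactly the edges of the corresponding prefix cut. So we obtain a
smallest prefix cut whenever its size is at most $k$, and Lemma~\ref{lem:layout}
gives the guarantee. A side is listed by walking along the vertex list, away from
the reported link.
\end{proof}

\section{Greedy Tree Packings}\label{sec:packing}

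Let $H$ be a connected graph whose edges have a fixed tie-breaking order. Its
\emph{greedy packing} $T_1,\dots,T_r$ is defined as follows. The \emph{load}
$L_i(e)$ is the number of trees among $T_1,\dots,T_i$ that contain $e$, and
$T_{i+1}$ is the minimum spanning tree for the weights $L_i$.

\begin{lemma}\label{lem:pack}
Let $j\ge2$, let $H$ have at most $M\ge2$ edges, and suppose that $H+uv$ is
$j$-edge-connected. If $r\ge j^3\ln M$, then every cut of $H$ of size less than
$j$ is induced by an edge of the $u$--$v$ path in some $T_i$.
\end{lemma}

\begin{proof}
A partition of $V$ into $p\ge2$ parts has at least $pj/2-1\ge(p-1)j/2$ edges of
$H$ between different parts. Let $y\ge0$ be any edge weights, and let $p(\theta)$
be the number of components formed by the edges of weight at most $\theta$. A
minimum spanning tree $T$ has exactly $p(\theta)-1$ edges heavier than $\theta$,
so
\[
y(T)=\int_0^\infty(p(\theta)-1)\,d\theta
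\le\frac2j\int_0^\infty|\{e:y(e)>\theta\}|\,d\theta=\frac2j\,y(E(H)).
\]
Apply this to $y_i(e)=(1+1/j)^{L_i(e)}$, for which $T_{i+1}$ is a minimum spanning
tree. The total weight starts at no more than $M$. Passing from $y_i$ to $y_{i+1}$
adds $y_i(T_{i+1})/j$ to it, and so multiplies it by at most $1+2/j^2$. Hence
every edge $e$ satisfies
\[
L_r(e)\ln(1+1/j)\le\ln M+\frac{2r}{j^2}\le\frac{(2j+1)\,r}{j^3}.
\]
Since $\ln(1+1/j)\ge(2j-1)/(2j^2)$, a cut with at most $j-1$ edges has total load
at most
\[
2r\cdot\frac{(j-1)(2j+1)}{j(2j-1)}=2r\cdot\frac{2j^2-j-1}{2j^2-j}<2r .
\]
So some $T_i$ contains exactly one edge $g$ of the cut, and $g$ induces the cut.
The cut separates $u$ from $v$ because $H+uv$ is $j$-edge-connected. Thus $g$ lies
on the $u$--$v$ path.
\end{proof}

\begin{lemma}[Thorup and Karger~\cite{TK00}]\label{lem:packupdate}
Suppose that $H$ stays connected and has at most $M=n^{O(1)}$ edges. Its greedy
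packing can be built in $O(Mr\log^4n)$ time and maintained in $O(r^2\log^4n)$
amortized time per update. An update changes each tree by $O(r)$ swaps.
\end{lemma}

\begin{proof}
Compare the packings of $H$ and $H-f$, writing primes for the latter. This covers
both insertions and deletions. We show by induction on $i$ that
$L'_i(e)\ge L_i(e)$ for all $e\ne f$. The step is immediate if
$L'_{i-1}(e)>L_{i-1}(e)$ or $e\notin T_i$. Otherwise $e$ is the lightest edge of
some cut under $L_{i-1}$. Its weight is the same under $L'_{i-1}$, and no other
weight is smaller than before, so $e\in T'_i$.

Both $L_i$ and $L'_i$ sum to $i(n-1)$, and $L_i(f)\le i$. So they differ on at
most $i$ edges besides $f$. Keep each $T_i$ in an instance of
Theorem~\ref{thm:msf}, and treat the instances in order. The $i$-th one receives
the update and fewer than $i$ weight changes. We change a weight by inserting a
new copy of the edge and then deleting the old copy. The graph then stays
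connected, so each step causes at most one swap. The changes of $L_i$ are read off
from those of $L_{i-1}$ and $T_i$.
\end{proof}

\section{The Dynamic Algorithm}\label{sec:dynamic}

We first reduce to a connected graph. Fix a path $W$ through all the vertices, and
maintain a minimum spanning tree of $G+W$ in which the edges of $W$ are heavier
than those of $G$. Its edges from $G$ form a spanning forest of $G$. Its edges
from $W$, the \emph{connectors}, form a tree on the components of $G$. Let $G^+$
be $G$ together with $k+1$ copies of each connector. This graph is connected, and
an update of $G$ causes $O(k)$ updates of $G^+$.

\begin{lemma}\label{lem:connect}
A cut of $G^+$ of size at most $k$ is a proper cut of $G$ with the same edges. For
every proper cut of $G$ there is a cut of $G^+$ that is no larger.
\end{lemma}

\begin{proof}
A cut of $G^+$ of size at most $k$ contains an edge but no connector, which proves
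the first claim. Given a proper cut of $G$, restrict it to a component $K$ in
which it cuts an edge. Place every other component on the side of the vertex of
$K$ to which its branch of the connector tree is attached. No connector is then
cut.
\end{proof}

It therefore suffices to maintain a minimum cut of $G^+$ when its size is at most
$k$. For each $j=2,\dots,k+1$ we run one \emph{tester}. It stores a graph $H_j$
consisting of $G^+$ and some additional edges, called \emph{ghosts}.

\begin{algo}[Dynamic Minimum Proper Cut]\label{alg:main}
Time is divided into epochs. An epoch that starts with $m$ edges in $G$ lasts for
$n+m$ updates, and everything is rebuilt at its start. Let $M=O(k(n+m))$ bound the
number of edges that any $H_j$ ever contains during the epoch.

\smallskip\noindent Data structure of tester $j$:
\begin{enumerate}
\item The graph $H_j$, a list of its ghosts, and two distinct vertices $u,v$.
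\item The greedy packing of $H_j$ with $r=\lceil j^3\ln M\rceil$ trees
(Lemma~\ref{lem:packupdate}).
\item For each tree, a TreeCut instance for $H_j$, that tree and $(u,v)$
(Theorem~\ref{thm:treecut}).
\end{enumerate}
The packing and the instances are updated after every change of $H_j$ or $(u,v)$.
The tester \emph{has a cut} if one of its instances reports a cut of size less
than $j$.

\smallskip\noindent Preprocessing, for each $j$:
\begin{enumerate}
\item Take $j$ copies of every edge of $W$ as ghosts, choose $u\ne v$ arbitrarily,
and build the data structure. Then run Step~\ref{step:loop} below.
\end{enumerate}
Processing an update of $G$, for each $j$:
\begin{enumerate}
\item Insert into $H_j$ every edge inserted into $G^+$. Every edge deleted from
$G^+$ remains in $H_j$ and becomes a ghost.
\item\label{step:loop} While there is a ghost and the tester has no cut, delete a
ghost from $H_j$ and let $u,v$ be its ends.
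\end{enumerate}
Output:
\begin{enumerate}
\item Return the cut of the tester with the smallest $j$ that has one. If no
tester has a cut, report that $G$ has no proper cut of size at most $k$.
\end{enumerate}
\end{algo}

\subsection{Correctness}

\begin{lemma}\label{lem:tester}
The graph $H_j+uv$ is always $j$-edge-connected. After Step~\ref{step:loop},
tester $j$ has a cut if and only if $G^+$ is not $j$-edge-connected.
\end{lemma}

\begin{proof}
While the first claim holds, $H_j$ is connected, as $j\ge2$. Moreover,
Lemma~\ref{lem:pack} and Theorem~\ref{thm:treecut} then show that the tester has a
cut exactly when $H_j$ is not $j$-edge-connected. The first claim holds initially
because of the ghosts, and insertions preserve it. A ghost is deleted only when
the tester has no cut, that is, when $H_j$ is $j$-edge-connected. The new graph
$H_j+uv$ is then the old $H_j$, so the claim is preserved here too.

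Suppose that the loop ends with a cut. Since $G^+\subseteq H_j$, this cut has size
less than $j$ in $G^+$. If the loop ends without a cut, then no ghost is left, and
$G^+=H_j$ is $j$-edge-connected.
\end{proof}

Let $\lambda\ge1$ be the minimum cut size of $G^+$. If $\lambda>k$, then no tester
has a cut. If $\lambda\le k$, then the first tester with a cut is $j=\lambda+1$.
Its cut has at most $\lambda$ edges in $H_j$ and at least $\lambda$ edges in
$G^+$. So it contains no ghost and is a minimum cut of $G^+$. In both cases the
output is correct by Lemma~\ref{lem:connect}.

\subsection{Running time}

During an epoch, each of the at most $M$ edges of $H_j$ is inserted once and
deleted at most once. So each tester makes $O(M)$ changes to $H_j$ and $(u,v)$,
including all iterations of Step~\ref{step:loop}. By Lemma~\ref{lem:packupdate},
its packing costs $O(Mr^2\log^4n)$, and each of its $r$ TreeCut instances can be
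given the bound $Q=O(Mr)$. There are $k$ testers and $r=O(k^3\log n)$, so by
Theorem~\ref{thm:treecut} the epoch takes time
\[
k\cdot O(Mr^2)\cdot\Lambda^{O(1)}=(n+m)\,\Lambda^{O(1)} .
\]
This includes the rebuilding and the maintenance of the connectors.

An epoch of length $n+m$ adds at most $n+m$ edges, so the next epoch is at most
twice as long. We charge the first epoch to the preprocessing, and every later
epoch to the updates of the one before it. For an initial graph with $m$ edges and
$U$ updates, the total is $(n+m+U)\,\Lambda^{O(1)}$. This proves
Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{99}\small

\bibitem{AHLT05} S.~Alstrup, J.~Holm, K.~de Lichtenberg, and M.~Thorup.
Maintaining information in fully dynamic trees with top trees.
\emph{ACM Trans. Algorithms} 1(2), 2005.

\bibitem{dVC25} T.~de Vos and A.~B.~G. Christiansen.
Tree-packing revisited: Faster fully dynamic min-cut and arboricity.
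\emph{SODA}, 2025.

\bibitem{EHL25} A.~El-Hayek, M.~Henzinger, and J.~Li.
Fully dynamic approximate minimum cut in subpolynomial time per operation.
\emph{SODA}, 2025. arXiv:2412.15069.

\bibitem{EHL26} A.~El-Hayek, M.~Henzinger, and J.~Li.
Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in
subpolynomial time. \emph{SODA}, 2026. arXiv:2512.13105.

\bibitem{EHLZ26} A.~El-Hayek, M.~Henzinger, D.~R. Lolck, and D.~W. Zheng.
Fully dynamic exact minimum cut in graphs with low edge connectivity.
arXiv:2612.37916, 2026.

\bibitem{EGIS96} D.~Eppstein, Z.~Galil, G.~F. Italiano, and T.~H. Spencer.
Separator based sparsification I: Planarity testing and minimum spanning trees.
\emph{J. Comput. Syst. Sci.} 52(1), 1996.

\bibitem{Fre97} G.~N. Frederickson.
Ambivalent data structures for dynamic 2-edge-connectivity and $k$ smallest
spanning trees. \emph{SIAM J. Comput.} 26(2), 1997.

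\bibitem{GRST21} G.~Goranci, H.~R\"acke, T.~Saranurak, and Z.~Tan.
The expander hierarchy and its applications to dynamic graph algorithms.
\emph{SODA}, 2021. arXiv:2005.02369.

\bibitem{HK97} M.~Henzinger and V.~King.
Maintaining minimum spanning trees in dynamic graphs. \emph{ICALP}, 1997.

\bibitem{HLRW24} M.~Henzinger, J.~Li, S.~Rao, and D.~Wang.
Deterministic near-linear time minimum cut in weighted graphs. \emph{SODA}, 2024.

\bibitem{HLT01} J.~Holm, K.~de Lichtenberg, and M.~Thorup.
Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum
spanning tree, 2-edge, and biconnectivity. \emph{J. ACM} 48(4), 2001.

\bibitem{JS21} W.~Jin and X.~Sun.
Fully dynamic $s$-$t$ edge connectivity in subpolynomial time.
\emph{FOCS}, 2021. arXiv:2004.07650.

\bibitem{JST24} W.~Jin, X.~Sun, and M.~Thorup.
Fully dynamic min-cut of superconstant size in subpolynomial time.
\emph{SODA}, 2024. arXiv:2401.09700.

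\bibitem{Kar00} D.~R. Karger.
Minimum cuts in near-linear time. \emph{J. ACM} 47(1), 2000.

\bibitem{KK26} Y.~Kenneth-Mordoch and R.~Krauthgamer.
Fully dynamic edge connectivity in $\tilde O(n^{12/13})$ time.
arXiv:2607.10689, 2026.

\bibitem{MPY26} S.~Meierhans, M.~Probst Gutenberg, and Y.-C. Yeh.
Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with
polylogarithmic worst-case update time. arXiv:2610.00491, 2026.

\bibitem{NI92} H.~Nagamochi and T.~Ibaraki.
A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a
$k$-connected graph. \emph{Algorithmica} 7, 1992.

\bibitem{PST95} S.~A. Plotkin, D.~B. Shmoys, and \'E.~Tardos.
Fast approximation algorithms for fractional packing and covering problems.
\emph{Math. Oper. Res.} 20(2), 1995.

\bibitem{Tho07} M.~Thorup.
Fully-dynamic min-cut. \emph{Combinatorica} 27(1), 2007.

\bibitem{TK00} M.~Thorup and D.~R. Karger.
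Dynamic graph algorithms with applications. \emph{SWAT}, 2000.

\end{thebibliography}
\end{document}
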